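\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\End}{\operatorname{End}}
\begin{document}

\title{Stable Ranks and Cancellation over Algebras of Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bass stable rank of any associative algebra over an infinite
field is at most one more than its Gelfand--Kirillov dimension $d$. No chain
condition, polynomial identity, or finite generation is assumed, and the bound
is sharp. Consequently all stably free modules of rank greater than $d$ are
free, and Bass's cancellation and stability theorems hold in their classical
ranges. We also obtain a cancellation theorem for finitely generated modules of
polynomial growth over arbitrary algebras, and show that exchange algebras of
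finite Gelfand--Kirillov dimension are strongly separative. For a C*-completion,
$d$ can be replaced by $d/2$. The results apply to every quantum space with a
coordinate algebra of polynomial growth, including the twisted multipullback
quantum spheres and the multipullback quantum projective spaces.

\begin{description}
\item[Keywords:] stable rank; Gelfand--Kirillov dimension; cancellation
problem; stably free module; exchange ring; quantum sphere; noncommutative
vector bundle

\item[AMS 2020 Mathematics Subject Classification:] 19B10; 16P90; 19A13; 46L85
\end{description}
\end{abstract}

\section{Introduction}

Over a finite-dimensional space, stably isomorphic vector bundles of large rank
are isomorphic, and the meaning of ``large'' depends only on the dimension. The
algebraic form of this principle is due to Bass \cite{Bass}. He showed that a
commutative noetherian ring of dimension $d$ has stable rank at most $d+1$, and
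that a bound on the stable rank of any ring yields cancellation of projective
modules and stability of linear groups. Rieffel \cite{Ri} brought stable ranks
into C*-algebra theory, where they became a main tool for studying vector
bundles over quantum spaces.

To estimate the stable rank of a quantum space, one usually needs detailed
knowledge of its structure. For example, Sheu \cite{Sh} used groupoid models and
composition sequences of Toeplitz algebras to show that, over the multipullback
quantum sphere $\mathbb{S}_{H}^{2n+1}$ of \cite{HNPSZ}, the vector bundles of
rank at least $\lfloor n/2\rfloor+3$ are trivial. He also raised the
cancellation problem for the twisted spheres $\mathbb{S}_{H,\theta}^{2n+1}$ and
the quantum projective spaces $\mathbb{P}^{n}(\mathcal{T})$. Each of these
spaces has a dimension that can be read off from its generators and relations,
namely the degree of growth, or Gelfand--Kirillov dimension, of its coordinate
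algebra. This suggests a general question: does that number alone control
cancellation?

The known extensions of Bass's theorem use chains of ideals. Heitmann \cite{He}
removed the noetherian hypothesis for commutative rings. The closest
noncommutative result is Stafford's theorem \cite{St77,St81} that a right
noetherian ring has stable rank at most one more than its Krull dimension; see
also \cite{St:gen} and \cite[Chapter 11]{MR}. The Krull dimension can in turn be
compared with growth under further hypotheses such as finite partitivity
\cite[Chapter 8]{MR}. But algebras of polynomial growth are often not
noetherian. This is already the case for the algebra generated by a proper
isometry and its adjoint, which contains infinitely many orthogonal idempotents.

In this paper, we prove that
\[
\sr(R)\leq\GK(R)+1
\]
for every algebra $R$ over an infinite field (Theorem 2). Equality holds for the
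polynomial algebras over $\mathbb{R}$ and $\mathbb{C}$. We are not aware of an
earlier proof that finite Gelfand--Kirillov dimension implies finite stable
rank, even for noetherian algebras. The inequality is a special case of a
theorem on generating sets of modules (Theorem 1). From it we derive
cancellation for finitely generated modules that need not be projective
(Theorem 3), and a positive answer to the separativity problem of \cite{AGOP}
for exchange algebras of finite Gelfand--Kirillov dimension (Theorem 4). A
separate and much shorter argument gives the classical topological range for
C*-completions (Theorem 5).

Our proof adjoins a central indeterminate $\lambda$ and treats high powers of
$\lambda$ as small. In this it is modelled on the perturbation arguments of
\cite{Ri,HV}, and its use of generic scalars is related to that of Goodearl and
Menal \cite{GM}. The difficulty is that an element $\lambda$-adically close to a
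generator of a module need not be a generator. We show that the quotient by such
an element nevertheless has degree of growth smaller by at least one. This
takes the place of noetherian induction.

Several questions remain. Our proof needs infinitely many scalars, and we do not
know whether the inequality holds over finite fields. We do not prove an
analogue of Serre's splitting theorem, so our cancellation statements assume a
summand of the required size. Nor do we classify modules of low rank.

\section{Notations}

Throughout, $k$ is an infinite field, algebras are associative, unital and
nonzero, and modules are left modules. For a field extension $K$ of $k$ and a
$k$-vector space $M$, we write $M_{K}:=K\otimes_{k}M$. For an indeterminate
$\lambda$, we regard $M[\lambda]:=k[\lambda]\otimes_{k}M$ as a subset of
$M_{k(\lambda)}$, and $w(0)$ denotes the constant term of $w\in M[\lambda]$.

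For a module $M$ over a $k$-algebra $R$, we put
\[
\delta(M):=\sup_{V,M_{0}}\ \liminf_{n\rightarrow\infty}
\frac{\log\dim V^{n}M_{0}}{\log n},
\]
where $V\subset R$ and $M_{0}\subset M$ range over the finite-dimensional
subspaces with $1\in V$, and $\log0:=-\infty$. The same formula with $\limsup$
defines the Gelfand--Kirillov dimension $\GK(M)$ \cite{KL}. Thus
$\delta(M)\leq\GK(M)$, and we state all results with the smaller number
$\delta$. It does not increase on passing to a submodule, a quotient module, or
a subalgebra, and $\delta(M)<0$ only for $M=0$.

Suppose that $V$ generates $R$ and $M_{0}$ generates $M$. Any other pair
$(W,N_{0})$ satisfies $W^{n}N_{0}\subset V^{cn}M_{0}$ for some $c$ and all
$n\geq1$, so the supremum is attained at $(V,M_{0})$. In this finitely generated
situation, $\delta(M_{K})$, computed over $K$, therefore equals $\delta(M)$.
Furthermore $\delta(M)<1$ implies $\dim M<\infty$, since otherwise the spaces
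$V^{n}M_{0}$ increase strictly.

We view $a=(a_{1},\dots,a_{n})\in M^{n}$ as a column, on which matrices over $R$
act from the left. If $a_{1},\dots,a_{n},b$ generate $M$, we call $(a;b)$ a
\emph{generating family}. It is \emph{reducible} if the elements $a_{i}+t_{i}b$
generate $M$ for some $t_{1},\dots,t_{n}\in R$. The \emph{stable rank} $\sr(R)$
is the least $n\geq1$ such that every generating family
$(a_{1},\dots,a_{n};b)$ of the module $R$ is reducible. We use two simple facts.

\begin{description}
\item[(R1)] Reducibility is unchanged when $a$ is replaced by $ga+\tau b$ with
$g\in GL_{n}(R)$ and $\tau\in R^{n}$, because the columns $ga+\tau b+tb$ and
$a+g^{-1}(\tau+t)b$ generate the same submodule. In particular, we may add to
any $a_{i}$ left multiples of $b$ and of the other $a_{j}$.

\item[(R2)] If $(a;b)$ is reducible in $M_{K}$ for a rational function field
$K=k(\nu_{1},\dots,\nu_{s})$, then it is reducible in $M$. Indeed, reducibility
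is expressed by a single identity $b=\sum y_{i}(a_{i}+t_{i}b)$ with
$y_{i},t_{i}\in R_{K}$. Since $k$ is infinite, we can evaluate it at a point of
$k^{s}$ where no denominator vanishes.
\end{description}

\section{Growth of generic quotients}

In this section $R$ is a finitely generated $k$-algebra and $C=R\xi$ is a cyclic
module. The next result plays the part of a hypersurface section. Right
multiplication by an element of $R$ need not induce an endomorphism of $C$, so
we work with ranks of linear maps between finite-dimensional subspaces.

\medskip
\textbf{Proposition 1}. Let $u\in R$, and let $f,p\in k[X]$ generate the unit
ideal of $k[X]$. Put $L:=k(\mu)$ and $K:=L(\lambda)$ for indeterminates
$\mu,\lambda$. If $w\in C_{L}[\lambda]$ satisfies
\[
w(0)=\bigl(f(u)+\mu p(u)\bigr)\xi,
\]
then $\delta(C_{K}/R_{K}w)\leq\delta(C)-1$.

\medskip
Proof. Let $D\geq1$ bound the degrees of $f$ and $p$. Choose a
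finite-dimensional generating subspace $V$ of $R$ that contains
$1,u,\dots,u^{D}$ and is so large that $w\in(V\xi)_{L}[\lambda]$. Put
$C_{j}:=V^{j}\xi$ and $h(j):=\dim C_{j}$, with $C_{j}:=0$ for $j<0$. Let
$h^{\prime}(j)$ be the $K$-dimension of the image of $(C_{j})_{K}$ in
$C_{K}/R_{K}w$. Write $f_{\alpha}:=f+\alpha p$.

Fix $n\geq1$. For $\alpha\in k$ and $j\leq n+1$, let $Q_{j}^{\alpha}$ be the
image of $C_{j}$ in
\[
Q^{\alpha}:=C_{n+1}/V^{n}f_{\alpha}(u)\xi.
\]
Its dimension
\[
\dim\bigl(C_{j}+V^{n}f_{\alpha}(u)\xi\bigr)-\dim V^{n}f_{\alpha}(u)\xi
\]
is a difference of ranks of matrices whose entries are polynomials in $\alpha$.
Let $q(j)$ be the corresponding dimension over $L$ with $\mu$ in place of
$\alpha$. All but finitely many $\alpha\in k$ are \emph{good}, in the sense that
$f_{\alpha}\neq0$ and $\dim Q_{j}^{\alpha}=q(j)$ for every $j\leq n+1$.

Let $1\leq J\leq n$, and choose distinct good elements
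$\alpha_{1},\dots,\alpha_{J}$. Any two of the polynomials $f_{\alpha_{i}}$
generate an ideal containing $f$ and $p$, so they are comaximal. By the Chinese
remainder theorem, there are polynomials $e_{i},g_{ij}$ of degree at most $JD$
such that
\[
e_{i}=1+g_{ii}f_{\alpha_{i}},\qquad e_{i}=g_{ij}f_{\alpha_{j}}\quad(j\neq i).
\]
All $e_{i}(u)$ and $g_{ij}(u)$ lie in $V^{J}$. So for
$z_{1},\dots,z_{J}\in V^{n-J}$, the element $\sum_{i}z_{i}e_{i}(u)\xi$ lies in
$C_{n}$ and has the same image as $z_{j}\xi$ in $Q^{\alpha_{j}}$ for each $j$.
Hence the image of the diagonal map
\[
C_{n}/C_{n-2J}\longrightarrow\bigoplus_{j=1}^{J}
Q^{\alpha_{j}}/Q_{n-2J}^{\alpha_{j}}
\]
contains $\bigoplus_{j}Q_{n-J}^{\alpha_{j}}/Q_{n-2J}^{\alpha_{j}}$, and we get
\[
q(n-J)-q(n-2J)\leq\frac{h(n)-h(n-2J)}{J}.
\]
We add these inequalities over the powers of two $J\leq n$, together with the
evident inequality $q(n+1)-q(n-1)\leq h(n+1)-h(n-1)$. Since $n-2J<0$ for the
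last $J$, the result is
\begin{equation}
q(n+1)\leq h(n+1)-h(n-1)+\sum_{J=2^{i}\leq n}\frac{h(n)-h(n-2J)}{J}.
\label{eq:q}
\end{equation}

Now consider the $K$-linear map $(V^{n})_{K}\rightarrow(C_{n+1})_{K}$ given by
$z\mapsto zw$. In bases defined over $k$, its matrix has entries in
$L[\lambda]$. Its rank is at least the rank at $\lambda=0$, which is
$h(n+1)-q(n+1)$. Thus $h^{\prime}(n+1)\leq q(n+1)$, and so $h^{\prime}(n+1)$ is
bounded by the right side of (\ref{eq:q}), for every $n\geq1$.

Finally we sum this bound over $N\leq n<2N$. As $h$ is nondecreasing,
telescoping gives
\[
\sum_{n=N}^{2N-1}\bigl(h(n)-h(n-2J)\bigr)\leq2Jh(2N),\qquad
\sum_{n=N}^{2N-1}\bigl(h(n+1)-h(n-1)\bigr)\leq2h(2N).
\]
At most $\log_{2}N+2$ values of $J$ occur, and $h^{\prime}$ is nondecreasing.
Therefore
\[
h^{\prime}(N)\leq\frac{2(\log_{2}N+3)}{N}\,h(2N)\qquad\text{for all }N\geq1.
\]
Take $N=\lfloor N_{i}/2\rfloor$ along a sequence $N_{i}\rightarrow\infty$ for
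which $\log h(N_{i})/\log N_{i}$ tends to $\delta(C)$. The assertion follows.
$\square$

\medskip
\textbf{Corollary 1}. Let $a_{1},\dots,a_{r}\in C$, and let
$\nu_{1},\dots,\nu_{r}$ be elements of an extension field $K$ that are
algebraically independent over $k$. Then
\[
\delta\Bigl(C_{K}\Big/\sum_{j=1}^{r}R_{K}(a_{j}-\nu_{j}\xi)\Bigr)
\leq\delta(C)-r.
\]

Proof. For $r=1$, apply Proposition 1 with $f=1$, $p=0$,
$\lambda=\nu_{1}^{-1}$ and $w=\xi-\lambda a_{1}$, and use the invariance of
$\delta$ under field extension. The quotient is again cyclic, generated by the
image of $\xi$, so we can repeat the argument over $k(\nu_{1})$, and so on.
$\square$

\section{Stable ranks of algebras of polynomial growth}

By Corollary 1, any $n>\delta(C)$ elements of $C$ become generators after generic
multiples of $\xi$ are subtracted from them. In a reduction, however, only
multiples of $b$ may be added. We will use the operations in (R1) to imitate the
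generic perturbation of $n-1$ of the elements to high order in $\lambda$, and
then use these elements to bring the remaining one into the form required by
Proposition 1.

We need Bass's lemma \cite[Lemma 6.4]{Bass}: if $B$ is a finite-dimensional
algebra, $\alpha\in B$, and $\mathfrak{a}$ is a left ideal with
$B\alpha+\mathfrak{a}=B$, then $\alpha+\mathfrak{a}$ contains an invertible
element.

\medskip
\textbf{Proposition 2}. Let $C=R\xi$ be a cyclic module over a finitely
generated $k$-algebra $R$, and let $n\geq0$ be an integer with $n>\delta(C)$.
Then every generating family $(a_{1},\dots,a_{n};b)$ of $C$ is reducible.

\medskip
Proof. We use induction on $n$, for all infinite ground fields at once. If
$n=0$, then $C=0$. Let $n\geq1$ and $r:=n-1$. Write
\[
\xi=x_{1}a_{1}+\cdots+x_{n}a_{n}+x_{0}b=xa+\beta,
\]
where $x$ is the row $(x_{1},\dots,x_{r})$ over $R$, $a$ is the column
$(a_{1},\dots,a_{r})$, and $\beta:=x_{n}a_{n}+x_{0}b$. For $r=0$, the rows and
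columns are empty.

\smallskip
\emph{Step 1: a finite-dimensional quotient.} Let $c_{1},\dots,c_{r},\lambda$ be
indeterminates. Put $k_{1}:=k(c_{1},\dots,c_{r})$, and let $c$ be the column
with entries $c_{j}$. Let $S$ be the submodule of $C_{k_{1}(\lambda)}$ generated
by the entries of
\[
s:=a-\lambda c\,\xi.
\]
The elements $\lambda c_{j}$ are algebraically independent over $k$, and
$\delta(C)-r<1$. So $C_{k_{1}(\lambda)}/S$ is finite-dimensional by Corollary 1.

The constant terms
\[
S_{0}:=\{\sigma(0):\sigma\in S\cap C_{k_{1}}[\lambda]\}
\]
form an $R_{k_{1}}$-submodule of $C_{k_{1}}$ containing $a_{1},\dots,a_{r}$.
Suppose that some elements of $C_{k_{1}}$ are linearly dependent over
$k_{1}(\lambda)$ modulo $S$. We can choose a relation whose coefficients are
polynomials in $\lambda$ that do not all vanish at $0$. Setting $\lambda=0$
shows that the elements are dependent over $k_{1}$ modulo $S_{0}$. Hence
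\[
F:=C_{k_{1}}/S_{0}
\]
is finite-dimensional over $k_{1}$.

\smallskip
\emph{Step 2: the choice of $u$ and $p$.} We claim that there are
$t,u\in R_{k_{1}}$ and $p\in k_{1}[X]$ such that
\begin{equation}
u\xi-a_{n}-tb\in S_{0},\qquad p(u)\xi\in S_{0},\qquad p(0)\neq0.
\label{eq:up}
\end{equation}
If $F=0$, take $t=0$, $u=1$ and $p=1$. Otherwise let $B$ be the image of
$R_{k_{1}}$ in $\End_{k_{1}}(F)$, and let $I\subset B$ be the annihilator of the
image $\bar{\xi}$ of $\xi$. The images of $a_{n}$ and $b$ generate $F$. Writing
them as $\alpha\bar{\xi}$ and $\gamma\bar{\xi}$ with $\alpha,\gamma\in B$, we
have $B\alpha+(B\gamma+I)=B$. By Bass's lemma, $\alpha+\bar{t}\gamma+\iota$ is
invertible for some $\bar{t}\in B$ and $\iota\in I$. Let $u$ and $t$ be lifts of
this element and of $\bar{t}$, and let $p$ be the minimal polynomial of $u$
acting on $F$. Then (\ref{eq:up}) holds.

Choose $\sigma,\sigma^{\prime}\in S\cap C_{k_{1}}[\lambda]$ with
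\[
\sigma(0)=u\xi-a_{n}-tb,\qquad\sigma^{\prime}(0)=p(u)\xi.
\]
Both are combinations of the entries of $s$ with coefficients in
$R_{k_{1}(\lambda)}$. These coefficients have a common denominator
$\lambda^{m}\rho(\lambda)$, with $m\geq1$, $\rho\in k_{1}[\lambda]$ and
$\rho(0)=1$. Multiplying $\sigma$ and $\sigma^{\prime}$ by $\rho$ does not change
their constant terms, so we may assume that $\rho=1$.

Let $\mu$ be a further indeterminate, and put $L:=k_{1}(\mu)$ and
$K:=L(\lambda)$. We have obtained a row $y$ of length $r$ over $R_{K}$ such that
\begin{equation}
ys=\sigma+\mu\sigma^{\prime},\qquad\lambda^{m}y\text{ has entries in }
R_{L}[\lambda].
\label{eq:y}
\end{equation}

\smallskip
\emph{Step 3: elementary operations.} Let $T$ be the $r\times r$ matrix
$\lambda cx$, and define
\begin{align*}
a^{\prime}&:=a-(1+T+\cdots+T^{m-1})\lambda c\,\beta,\\
w&:=a_{n}+tb+y(1-T)a^{\prime}.
\end{align*}
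The first line adds multiples of $a_{n}$ and $b$ to $a_{1},\dots,a_{r}$. The
second adds multiples of $b$ and of the new entries
$a_{1}^{\prime},\dots,a_{r}^{\prime}$ to $a_{n}$. So $(a^{\prime},w;b)$ is a
generating family of $C_{K}$, and by (R1) and (R2) it suffices to show that this
family is reducible.

Since $s=a-\lambda c(xa+\beta)=(1-T)a-\lambda c\beta$, we have
\[
(1-T)a^{\prime}=(1-T)a-(1-T^{m})\lambda c\beta=s+\lambda T^{m}c\beta.
\]
Together with (\ref{eq:y}), this gives
\[
w=a_{n}+tb+\sigma+\mu\sigma^{\prime}+\lambda\,(\lambda^{m}y)(cx)^{m}c\,\beta.
\]
Thus $w\in C_{L}[\lambda]$ and
\[
w(0)=\bigl(u+\mu p(u)\bigr)\xi.
\]

\smallskip
\emph{Step 4: the induction.} The polynomials $X$ and $p$ generate the unit
ideal, because $p(0)\neq0$. By Proposition 1 over the field $k_{1}$, the cyclic
module $C^{\prime}:=C_{K}/R_{K}w$ satisfies
\[
\delta(C^{\prime})\leq\delta(C)-1<r.
\]
The image of $(a^{\prime};b)$ is a generating family of $C^{\prime}$. By the
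induction hypothesis over $K$, there is a column $t^{\prime}$ over $R_{K}$ such
that the entries of $a^{\prime}+t^{\prime}b$ generate $C^{\prime}$. Together
with $w$ they generate $C_{K}$. So $(a^{\prime},w;b)$ is reducible. $\square$

\medskip
Next we remove the assumptions that the module is cyclic and that the algebra is
finitely generated.

\medskip
\textbf{Theorem 1}. Let $R$ be any algebra over an infinite field. Let $M$ be an
$R$-module generated by $g\geq1$ elements, with $\delta(M)\leq d$ for a real
number $d\geq0$. If $n\geq g+\lfloor d\rfloor$, then every generating family
$(a_{1},\dots,a_{n};b)$ of $M$ is reducible.

\medskip
Proof. Let $\xi_{1},\dots,\xi_{g}$ generate $M$. Express each of the two
generating sets in terms of the other, and let $R^{\prime}$ be the subalgebra
generated by the coefficients. Both sets generate the same $R^{\prime}$-module
$M^{\prime}$, we have $\delta(M^{\prime})\leq d$, and a reduction in
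$M^{\prime}$ is also one in $M$. So we may assume that $R$ is finitely
generated.

The case $g=1$ is Proposition 2. Let $g>1$, and consider the cyclic module
$C:=M/\sum_{j<g}R\xi_{j}$. Write $\xi_{g}=\sum_{i<n}x_{i}a_{i}+\beta$ with
$\beta\in Ra_{n}+Rb$. Then $(a_{1},\dots,a_{n-1};\beta)$ gives a generating
family of $C$, and $n-1>d$. By Proposition 2, suitable elements
$a_{i}^{\prime}=a_{i}+t_{i}\beta$, $i<n$, generate $C$. Adding a combination of
them to $a_{n}$, we get an element $w$ with the same image in $C$ as $\xi_{g}$.

Now $M/Rw$ is generated by $\xi_{1},\dots,\xi_{g-1}$. By induction on $g$, its
generating family $(a_{1}^{\prime},\dots,a_{n-1}^{\prime};b)$ is reducible.
Hence $(a_{1}^{\prime},\dots,a_{n-1}^{\prime},w;b)$ is reducible in $M$, and
(R1) completes the proof. $\square$

\medskip
\textbf{Theorem 2}. Every algebra $R$ over an infinite field with
$\delta(R)<\infty$ satisfies
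\[
\sr(R)\leq\lfloor\delta(R)\rfloor+1\leq\GK(R)+1.
\]

Proof. Apply Theorem 1 with $M=R$ and $g=1$. $\square$

\medskip
The bound is attained for every $d$. The algebra $k[X_{1},\dots,X_{d}]$ has
stable rank $d+1$ for $k=\mathbb{R}$ by Vaserstein \cite{Va71}, and for
$k=\mathbb{C}$ by a theorem of Suslin (see \cite[Section 11.5]{MR}).

For any ring of stable rank at most $N$, the assertions of the next corollary
are theorems of Bass \cite{Bass}, Vaserstein \cite{Va69}, and van der Kallen
\cite{vdK}. Here $E_{s}(R)$ is the group generated by the elementary $s\times s$
matrices.

\medskip
\textbf{Corollary 2}. Let $\delta(R)<\infty$ and $N:=\lfloor\delta(R)\rfloor+1$.

\begin{enumerate}
\item[(i)] For $s\geq N+1$, the group $E_{s}(R)$ acts transitively on the
unimodular columns of length $s$.

\item[(ii)] The map $GL_{s}(R)\rightarrow K_{1}(R)$ is surjective for $s\geq N$,
and has kernel $E_{s}(R)$ for $s\geq N+1$.

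\item[(iii)] The map $H_{i}(GL_{s}(R);\mathbb{Z})\rightarrow
H_{i}(GL_{s+1}(R);\mathbb{Z})$ is bijective for $s\geq2i+N$.
\end{enumerate}

\section{Cancellation of modules}

A bound on the growth of a finitely generated module passes to its endomorphism
algebra. That algebra need not be finitely generated or noetherian, but
Theorem 2 requires neither. We combine this with Warfield's theorem \cite{Wa}:
if $\sr(\End_{R}(M))\leq N$ and $X$ has a direct summand isomorphic to $M^{N}$,
then $M\oplus X\cong M\oplus Y$ implies $X\cong Y$.

\medskip
\textbf{Theorem 3}. Let $M$ be a nonzero finitely generated module over any
$k$-algebra $R$. Suppose that $\delta(M)<\infty$, and put
$N:=\lfloor\delta(M)\rfloor+1$. Then $\sr(\End_{R}(M))\leq N$. If $X,Y$ are
arbitrary $R$-modules and $X$ has a direct summand isomorphic to $M^{N}$, then
\[
M\oplus X\cong M\oplus Y\quad\Longrightarrow\quad X\cong Y.
\]

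Proof. Let $M_{0}$ be a finite-dimensional generating subspace of $M$, and let
$W\ni1$ be a finite-dimensional subspace of $\End_{R}(M)$. Choose a
finite-dimensional subspace $V\ni1$ of $R$ with $WM_{0}\subset VM_{0}$. Since
endomorphisms commute with $R$, we get $W^{n}M_{0}\subset V^{n}M_{0}$. An
endomorphism is determined by its restriction to $M_{0}$, so
\[
\dim W^{n}\leq\dim M_{0}\cdot\dim V^{n}M_{0}.
\]
Thus $\delta(\End_{R}(M))\leq\delta(M)$. Now apply Theorem 2 and Warfield's
theorem. $\square$

\medskip
\textbf{Corollary 3}. Let $P,Q$ be finitely generated projective modules over a
$k$-algebra $R$, with $[P]=[Q]$ in $K_{0}(R)$. If $P$ has a free direct summand
of rank greater than $\delta(R)$, then $P\cong Q$. In particular, every finitely
generated stably free $R$-module of rank greater than $\GK(R)$ is free.

\medskip
Proof. We have $R^{m}\oplus P\cong R^{m}\oplus Q$ for some $m$. Cancel one copy
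of $R$ at a time by Theorem 3. $\square$

\medskip
The strict inequality is needed. Over the coordinate ring of the real
$2$-sphere, the tangent module is stably free of rank $2$ and is not free.

Theorem 3 gives the same $N$ for all finitely generated projective $R$-modules,
however small they are. When these modules have enough decompositions, this
uniformity removes the dependence on the dimension altogether. Recall that $R$
is an \emph{exchange ring} if for each $x\in R$ there is an idempotent $e\in Rx$
with $1-e\in R(1-x)$. Von Neumann regular rings are examples.

Let $\mathfrak{P}(R)$ be the monoid of isomorphism classes of finitely generated
projective $R$-modules, and write $x\leq y$ when $x$ is a summand of $y$. For an
exchange ring, $\mathfrak{P}(R)$ has \emph{refinement} \cite{AGOP}: if
$x_{1}+x_{2}=y_{1}+y_{2}$, then there are $z_{ij}$ with $x_{i}=z_{i1}+z_{i2}$ and
$y_{j}=z_{1j}+z_{2j}$. The separativity problem of \cite{AGOP} asks whether
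$2x=x+y=2y$ implies $x=y$ in such a monoid. For general exchange rings, the
recent example in \cite{RR0} gives a negative answer. The ring is called
\emph{strongly separative} if $2x=x+y$ already implies $x=y$.

\medskip
\textbf{Theorem 4}. Every exchange algebra $R$ over an infinite field with
$\delta(R)<\infty$ is strongly separative. If $R$ is also simple, then
$\mathfrak{P}(R)$ is cancellative and $\sr(R)=1$.

\medskip
Proof. Let $N:=\lfloor\delta(R)\rfloor+1$. Every finitely generated $R$-module
$M$ has $\delta(M)\leq\delta(R)$. So by Theorem 3,
\begin{equation}
v+y=v+z\ \text{ and }\ Nv\leq y\quad\Longrightarrow\quad y=z
\label{eq:N}
\end{equation}
in $\mathfrak{P}(R)$. We show that $x+y=x+z$ and $x\leq y$ imply $y=z$, which
gives strong separativity.

We use iterated refinement, a known device (compare \cite{We}). Start with
$(x_{0},y_{0},z_{0}):=(x,y,z)$. Refining $x_{j}+y_{j}=x_{j}+z_{j}$ gives
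\[
x_{j}=x_{j+1}+y_{j+1}=x_{j+1}+z_{j+1},\qquad y_{j}=y_{j+1}+c_{j+1},\qquad
z_{j}=z_{j+1}+c_{j+1},
\]
so the process can be repeated. With $c:=c_{1}+\cdots+c_{N}$, we get
\[
y=c+y_{N},\qquad z=c+z_{N},\qquad x+y_{N}=x+z_{N},
\]
and $Ny_{N}\leq y_{1}+\cdots+y_{N}\leq x$. Since $x\leq c+y_{N}$, refinement
gives $x=x^{\prime}+v$ with $x^{\prime}\leq c$ and $v\leq y_{N}$. Write
$c=x^{\prime}+c^{\prime}$. Adding $c^{\prime}$ to $x+y_{N}=x+z_{N}$ yields
$v+y=v+z$. As $Nv\leq x\leq y$, we conclude from (\ref{eq:N}) that $y=z$.

Now let $R$ be simple and $x+y=x+z$. To prove $y=z$, we may assume by symmetry
that $y\neq0$. Then $x\leq my$ for some $m$. By refinement, $x$ is a sum of $m$
elements each of which is $\leq y$, and these can be cancelled in turn. Finally,
an exchange ring with $\mathfrak{P}(R)$ cancellative has stable rank one
\cite[Theorem 9]{Yu}. $\square$

\medskip
In particular, every simple von Neumann regular algebra of finite
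Gelfand--Kirillov dimension over an infinite field is unit-regular, since for
regular rings this property is equivalent to stable rank one
\cite[Proposition 4.12]{Go}.

\section{Vector bundles over quantum spaces}

Let $A$ be a unital C*-algebra with a dense unital *-subalgebra $R$, which we
regard as the continuous and the polynomial functions on a quantum space. Growth
conditions in this setting were studied by Kirchberg and Vaillant \cite{KV}.
Corollary 3 governs the algebraic vector bundles. For the continuous ones, the
involution halves the bound.

Recall from \cite{Ri,HV} that $\sr(A)\leq n$ if and only if the tuples $x\in
A^{n}$ with $\sum x_{i}^{\ast}x_{i}$ invertible are dense in $A^{n}$. The
passage to $C([0,1],A)$ in the next proof is a standard device; compare
\cite{Ni}.

\medskip
\textbf{Theorem 5}. Suppose that $\delta(R)\leq d<\infty$. Then
$\sr(A)\leq\lfloor d/2\rfloor+1$. If $P,Q$ are finitely generated projective
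$A$-modules with $[P]=[Q]$ in $K_{0}(A)$, and $P$ has a free direct summand of
rank $r>(d-1)/2$, then $P\cong Q$.

\medskip
Proof. Let $2n>d$ and $x\in R^{n}$. Let $\Sigma$ be the set of
$z\in\mathbb{C}^{n}$ for which $\sum_{i}(x_{i}-z_{i})^{\ast}(x_{i}-z_{i})$ is not
invertible. For $z\in\Sigma$, some state $\varphi_{z}$ vanishes on this element.
Its GNS vector is an eigenvector of each $x_{i}$ with eigenvalue $z_{i}$. So for
the ordered monomials $x^{\alpha}:=x_{1}^{\alpha_{1}}\cdots x_{n}^{\alpha_{n}}$,
\[
\varphi_{z}\bigl((x^{\beta})^{\ast}x^{\alpha}\bigr)=\bar{z}^{\beta}z^{\alpha}.
\]
If $\Sigma$ had an interior point, the functions on the right would be linearly
independent on $\Sigma$. The elements $(x^{\beta})^{\ast}x^{\alpha}$ would then
be linearly independent in $R$, giving $\delta(R)\geq2n$. Hence $\Sigma$ has
empty interior, and there are arbitrarily small $z\notin\Sigma$. Since $R$ is
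dense in $A$, we get $\sr(A)\leq n$.

For the second assertion, by cancelling one copy of $A$ at a time we may assume
that
\[
G:=P\oplus A\cong Q\oplus A.
\]
Call $v\in G$ unimodular if $\psi(v)=1$ for some $A$-linear map
$\psi:G\rightarrow A$. For $v^{\prime}$ near such a $v$, the element
$\psi(v^{\prime})$ is invertible, so $v^{\prime}$ is unimodular and
$G=Av^{\prime}\oplus\ker\psi$. Thus the unimodular elements form an open set, on
which the isomorphism class of $G/Av$ is locally constant. There are unimodular
$v_{0},v_{1}$ with $G/Av_{0}\cong P$ and $G/Av_{1}\cong Q$.

Write $G=A^{r+1}\oplus G^{\prime}$. The C*-algebra $C([0,1],A)$ has the dense
*-subalgebra $R[t]$, and $\delta(R[t])\leq d+1<2(r+1)$. By the first assertion,
its stable rank is at most $r+1$. Taking adjoints, we see that the rows of length
$r+1$ over it that have a right inverse are dense. So an arbitrarily small change
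of the $A^{r+1}$-component of the path $(1-t)v_{0}+tv_{1}$ produces a path of
unimodular elements. Its endpoints are as close as we wish to $v_{0}$ and
$v_{1}$, and hence $P\cong Q$. $\square$

\medskip
For an integer $d$, the condition on $r$ reads $r\geq d/2$, as for bundles over
a $d$-dimensional CW-complex. Both bounds are sharp: we have
$\sr(C(\mathbb{S}^{d}))=\lfloor d/2\rfloor+1$ by \cite{Ri}, and $\mathbb{S}^{5}$
carries a nontrivial, stably trivial complex vector bundle of rank $2$.

We return to the spaces of \cite{HNPSZ,Sh}. For a real antisymmetric matrix
$\theta$, the C*-algebra $C(\mathbb{S}_{H,\theta}^{2n+1})$ is generated by
isometries $s_{0},\dots,s_{n}$ satisfying
\[
s_{j}s_{l}=e^{2\pi i\theta_{jl}}s_{l}s_{j},\quad
s_{j}s_{l}^{\ast}=e^{-2\pi i\theta_{jl}}s_{l}^{\ast}s_{j}\quad(j\neq l),\qquad
\prod_{j=0}^{n}(1-s_{j}s_{j}^{\ast})=0.
\]
Let $\mathcal{O}(\mathbb{S}_{H,\theta}^{2n+1})$ be the *-algebra that they
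generate. We denote by $C(\mathbb{P}_{\theta}^{n}(\mathcal{T}))$ and
$\mathcal{O}(\mathbb{P}_{\theta}^{n}(\mathcal{T}))$ the respective fixed-point
algebras for the circle action $s_{j}\mapsto\zeta s_{j}$. The second is dense in
the first by averaging, and $\theta=0$ gives $\mathbb{P}^{n}(\mathcal{T})$.

\medskip
\textbf{Corollary 4}. Let $n\geq1$ and let $\theta$ be arbitrary. Over each
algebra in the table, a finitely generated projective module with a free direct
summand of the indicated rank is determined up to isomorphism by its
$K_{0}$-class.
\[
\begin{array}{c|c|c|c|c}
\text{algebra} & \mathcal{O}(\mathbb{S}_{H,\theta}^{2n+1}) &
\mathcal{O}(\mathbb{P}_{\theta}^{n}(\mathcal{T})) &
C(\mathbb{S}_{H,\theta}^{2n+1}) & C(\mathbb{P}_{\theta}^{n}(\mathcal{T}))\\
\hline
\text{rank} & 2n+2 & 2n+1 & n+1 & n
\end{array}
\]

Proof. A word of length at most $m$ in the generators and their adjoints is a
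scalar multiple of a monomial
$\prod_{j}s_{j}^{\alpha_{j}}(s_{j}^{\ast})^{\beta_{j}}$ of total degree at most
$m$. If all $2n+2$ exponents are positive, the last defining relation expresses
this monomial through monomials of smaller degree. So the words of length at
most $m$ lie in the span of the $O(m^{2n+1})$ monomials that have a zero
exponent. The invariant ones among these also satisfy
$\sum\alpha_{j}=\sum\beta_{j}$, and there are $O(m^{2n})$ of them. Hence
\[
\delta\bigl(\mathcal{O}(\mathbb{S}_{H,\theta}^{2n+1})\bigr)\leq2n+1,\qquad
\delta\bigl(\mathcal{O}(\mathbb{P}_{\theta}^{n}(\mathcal{T}))\bigr)\leq2n.
\]
Now apply Corollary 3 and Theorem 5. $\square$

\medskip
For a particular quantum space, finer information can give a better range, as
Sheu's theorem does for $C(\mathbb{S}_{H}^{2n+1})$ when $n$ is large. The ranges
obtained here require only a count of monomials.

\end{document}
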